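\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Om{\Omega}
\def\pom{\partial\Omega}
\def\bom{\bar\Omega}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\B{\mathcal B}
\def\U{\mathcal U}
\def\eps{\varepsilon}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\title[A boundary Pogorelov theorem]{A Boundary Pogorelov Theorem for Oblique Problems of Monge-Amp\`ere Equations on Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Monge-Amp\`ere equation with a positive H\"older density and an oblique, possibly nonlinear, boundary condition,
\[\det D^2u=f(x)\ \text{ in }\Om,\qquad G(x,u,Du)=0\ \text{ on }\pom .\]
The dimension is arbitrary, and the smooth convex domain need not be uniformly convex. We prove that a weak solution is $C^{2,\alpha}$ near a boundary point if and only if it is strictly convex at that point and separates from its tangent plane along $\pom$ by at least $K|x|^4$, where $K$ depends only on the data. The exponent $4$ is optimal for $n\ge4$. We also give a necessary and sufficient condition for global classical solvability. It shows in particular that the Robin problem $D_\beta u=\gamma u$ has a $C^{2,\alpha}(\bom)$ solution for every smooth oblique field $\beta$.
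\end{abstract}

\maketitle

\noindent{\bf Key Words:} Monge-Amp\`ere equation, oblique boundary condition, Pogorelov estimate, Schauder regularity

\noindent{\bf AMS Mathematics Subject Classification:} 35J96, 35J25, 35B65.

\section{Introduction}

Throughout the paper solutions are convex, $n\ge2$ and $\alpha\in(0,1)$. The domain $\Om\subset\R^n$ is bounded and convex, with $C^4$ boundary and inward unit normal $\nu$. The density $f\in C^\alpha(\bom)$ satisfies $0<\lambda\le f\le\Lambda$. We study the problem
\begin{equation}\label{main}
\det D^2u=f(x)\ \text{ in }\Om,\qquad G(x,u,Du)=0\ \text{ on }\pom,
\end{equation}
where $G=G(x,z,p)\in C^3(\bom\times\R\times\R^n)$ and, for some $\eta>0$ and all $x\in\pom$,
\begin{equation}\label{G}
G\text{ is concave in }p,\qquad G_z\le0,\qquad G_p\cdot\nu\ge\eta,\qquad |G_p|\le\eta^{-1}.
\end{equation}
The main example is the oblique derivative condition $D_\beta u=\phi(x,u)$, with $\beta\cdot\nu>0$ and $\phi_z\ge0$.

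For $\beta=\nu$ and smooth data, classical solutions were found by Lions, Trudinger and Urbas \cite{LTU}, and Lyu \cite{Ly} has recently treated $f\in C^\alpha$. Other oblique conditions were studied for smooth data, under structure conditions, by Urbas \cite{U95,U98}, Li \cite{Li}, and Jiang and Trudinger \cite{JTr}. In all these works $\Om$ is uniformly convex, which supplies the barrier for the double normal derivative. For the Dirichlet problem, the boundary Schauder theory is due to Trudinger and Wang \cite{TW} and Savin \cite{S}. For the second boundary value problem it is due to Caffarelli \cite{C3}, and uniform convexity was removed by Chen, Liu and Wang \cite{CLW}; see also Collins and Tong \cite{CT}.

Jian and Tu \cite{JT} began the local Schauder theory of the condition $D_\beta u=\phi(x)$ on general convex domains, and settled the case $n=2$. For $n\ge3$ there are singular solutions with smooth data \cite{W}. In these dimensions Jian and Tu prove $C^{2,\alpha}$ regularity at $x_0\in\pom$ under the assumption
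\begin{equation}\label{qg}
u(x)-\ell_0(x)\le C_0|x-x_0|^2\quad\text{on }\pom,
\end{equation}
where $\ell_0$ is a supporting affine function. This assumption is itself a second derivative estimate. In the interior no such assumption is needed: by Pogorelov \cite{P} and Caffarelli \cite{C1,C2}, strict convexity alone gives regularity. Our aim is to find the corresponding condition at an oblique boundary.

Let $\Gamma\subset\pom$ be relatively open. A convex function $u\in Lip(\bom)$ is a {\sl weak solution on $\Om\cup\Gamma$} if it solves $\det D^2u=f$ in the sense of Aleksandrov and has the following property. Whenever $\varphi\in C^1(\bom)$ and $u-\varphi$ has a local maximum (minimum) at $x\in\Gamma$, we have $G(x,u,D\varphi)\ge0$ ($\le0$) at $x$. This includes the solutions in \cite{JT}, for which $D_\beta u$ is a one-sided derivative.

\begin{Theorem}\label{T1}
Let $u$ be a weak solution on $\Om\cup\Gamma$ and let $x_0\in\Gamma$. Then $u$ is $C^{2,\alpha}$ in a neighborhood of $x_0$ in $\bom$ if and only if there is an affine function $\ell_0$, with $\ell_0(x_0)=u(x_0)$ and $G(x_0,u(x_0),D\ell_0)=0$, such that
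\begin{itemize}
\item[(i)] $u>\ell_0$ in $\bom\setminus\{x_0\}$;
\item[(ii)] $u(x)-\ell_0(x)\ge K|x-x_0|^4$ for $x\in\pom$ near $x_0$.
\end{itemize}
Here $K$ is a constant depending only on $\Om$, $G$ and $\|\ell_0\|_{C^1(\bom)}$.
\end{Theorem}

Thus the upper bound \eqref{qg} is replaced by a weak quantitative form of strict convexity, and quartic separation with a large constant improves itself to quadratic separation. For $n\ge4$, quartic separation with a small constant is not enough, even in a ball (Example \ref{E1}). Theorem \ref{T1} comes from the following boundary version of Pogorelov's theorem.

\begin{Theorem}\label{T2}
Let $u$ be a weak solution on $\Om\cup\Gamma$ and let $\ell$ be affine. Suppose that $\pom\cap\{u\le\ell\}\subset\Gamma$ and that $G(x,u,D\ell)>0$ on this set. Then $u$ is locally $C^{2,\alpha}$ in $\{x\in\bom:u(x)<\ell(x)\}$, up to the boundary.
\end{Theorem}

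The same estimate decides when \eqref{main} has a global classical solution.

\begin{Theorem}\label{T3}
Suppose in addition that $G_z<0$, and that $G(x,z,0)\to+\infty$ as $z\to-\infty$, uniformly on $\pom$.
\begin{itemize}
\item[(i)] Problem \eqref{main} has a solution in $C^{2,\alpha}(\bom)$ if and only if there is a convex $u_0\in C^2(\bom)$ with $\det D^2u_0<f$ in $\bom$ and $G(x,u_0,Du_0)=0$ on $\pom$. The solution is then the only weak solution.
\item[(ii)] There is $\lambda_0=\lambda_0(\Om,G)$ such that this holds whenever $f>\lambda_0$. If $G(x,0,0)=0$ on $\pom$, then $\lambda_0=0$.
\end{itemize}
In particular, for all oblique $\beta\in C^3$ and all positive $\gamma\in C^3$, the problem $\det D^2u=f$ in $\Om$, $D_\beta u=\gamma u$ on $\pom$, has a unique solution in $C^{2,\alpha}(\bom)$.
\end{Theorem}

\begin{Remark}
A supersolution satisfying the boundary condition was used as a barrier by Jiang, Trudinger and Xiang \cite{JTX}, for the Neumann problem on uniformly convex domains. We require more smoothness of $\pom$ and $G$ than \cite{JT} and \cite{Ly}, so our theorems do not contain theirs. We do not know whether condition (ii) of Theorem \ref{T1} can be dropped when $n=3$, or when $u$ is strictly convex in a whole neighborhood of $x_0$.
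\end{Remark}

Without uniform convexity we have no direct bound for the double normal derivative, so the tangential derivatives must be estimated first. The difficulty is that the tangent directions rotate. This produces an error containing the mixed derivatives, which are not controlled inside $\Om$. We remove it by a contact transformation, which replaces the depth $d$ by $d(1+u_n/A)$ for a suitable constant $A$. The curvature of $\pom$ then appears in the equation multiplied by a strictly convex function of the normal derivative, and this convexity absorbs the error.

The transformed equation is concave only where $d\,u_{nn}$ is small compared with $A$. Section \ref{S3} obtains this smallness from the geometry of sections, and Section \ref{S4} proves the tangential estimate. Since $f$ cannot be differentiated, we use there a three-point maximum principle with a movable middle point, a device introduced by Hung, Liu and Trudinger \cite{HLT} for interior estimates. Section \ref{S5} bounds the remaining derivative by a two-point argument in the manner of \cite{IL}, with a logarithmic profile as in \cite{HLT}. In Section \ref{S6} we derive a maximum principle for the set where Hessians blow up, and prove Theorem \ref{T3}. Theorems \ref{T1} and \ref{T2} are proved in Section \ref{S7}, and Section \ref{S8} contains the examples.

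\section{Preliminaries}\label{S2}

We write $x=(x',x_n)$, and for a symmetric matrix $X$ we put $X[\xi,\zeta]=X_{ij}\xi_i\zeta_j$ and $X[\xi]=X[\xi,\xi]$. A ball on which $u$ is considered is understood to be intersected with $\bom$. A constant is {\sl universal} if it depends only on $n,\alpha,\lambda,\Lambda,\eta,\Om$, $\|f\|_{C^\alpha}$, $\sup|u|$, the $C^2$ norms of $G$ on bounded sets, and the radius of the ball in which the boundary condition is assumed. We denote universal constants by $c$ and $C$. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if also $b\lesssim a$.

We use the following facts; see \cite{C1,C2,F}. All functions in them are convex.
\begin{itemize}
\item[(a)] If $u,v\in C(\bom)$ and $\det D^2u\ge\det D^2v$, then $\max(u-v)$ is attained on $\pom$.
\item[(b)] If $\det D^2u\ge\lambda$ and $\ell$ supports $u$, then $|\{u<\ell+h\}|\lesssim h^{n/2}$.
\item[(c)] If $\lambda\le\det D^2u\le\Lambda$ and $\ell$ supports $u$, then $\{u=\ell\}$ is a single point or has no extreme point in $\Om$.
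\item[(d)] Let $S$ be convex with $B_1\subset S\subset B_L$, and let $\det D^2u=f$ in $S$, $u=0$ on $\partial S$. Then $-\inf u$ is comparable to $1$. On $\{u\le-s\}$ the quantities $\operatorname{dist}(\cdot,\partial S)^{-1}$, $|D^2u|$, $|(D^2u)^{-1}|$ and $[D^2u]_\alpha$ are bounded. The constants depend only on $n,\alpha,\lambda,\Lambda,[f]_\alpha,L$ and $s$.
\end{itemize}
For $u\in C^2(\bom)$ let $\ell_z$ be the tangent plane at $z$, and let $S_h(z)=\{x\in\bom:u<\ell_z+h\}$. Suppose that $S=S_h(z)\subset\Om$, and let $\|\cdot\|_S$ be the norm with unit ball $(S-z)\cap(z-S)$. After an affine normalization, (d) gives
\begin{equation}\label{sec}
|S|\approx h^{n/2},\qquad \sup_{x\in S}\|x-z\|_S\lesssim1,\qquad D^2u(x)[\xi]\approx h\|\xi\|_S^2\quad\text{for }x\in z+\tfrac12(\bar S-z).
\end{equation}

In the next two lemmas $u\in C^{2,\alpha}(\bom)$ solves the equation in $\Om$ and the boundary condition on $\pom\cap B_{2R}(x_0)$. The first is a local form of the gradient estimate in \cite{LTU}.

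\begin{Lemma}\label{grad}
We have $|Du|\le C$ in $B_R(x_0)$.
\end{Lemma}

\begin{proof}
Let $x\in\pom\cap B_{2R}(x_0)$ and $p=Du(x)\ne0$. By the interior ball condition, $x+c(\nu+p/|p|)\in\bom$. Convexity gives $p\cdot\nu+|p|\le C$, and hence $\big|p+|p|\nu\big|^2\le C|p|$. By \eqref{G}, $0=G(x,u,p)\le C-\eta|p|+C|p|^{1/2}$, so $|p|\le C$. For interior $x\in B_R(x_0)$, follow the ray from $x$ in the direction $Du(x)$, along which the slope of $u$ increases. The ray either meets $\pom\cap B_{2R}(x_0)$ or stays in $\Om$ for a length $R$. In both cases $|Du(x)|\le C$.
\end{proof}

\begin{Lemma}\label{schauder}
If $|D^2u|\le M$ in $B_R(x_0)$, then $\|u\|_{C^{2,\alpha}(B_{R/2}(x_0))}\le C_M$.
\end{Lemma}

\begin{proof}
The equation can be written as $F(D^2u)=f^{1/n}$ with $F$ concave and uniformly elliptic. For such equations, with a linear oblique condition $\beta\cdot Du=\psi$, Li and Zhang \cite{LZ} bound the local $C^{2,\alpha_0}$ norm up to the boundary by $C(\|u\|_{L^\infty}+\|f^{1/n}\|_{C^{\alpha_0}}+\|\psi\|_{C^{1,\alpha_0}})$. Here $\alpha_0\le\alpha$ is small.

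In a ball $B_s(y)$ with $y\in\pom$, take $\beta=G_p(y,u(y),Du(y))$ and $\psi=\beta\cdot Du-G(x,u,Du)$. Since $Du$ is Lipschitz, $[D\psi]_{\alpha_0}\le C_M+C_Ms[D^2u]_{\alpha_0}$. For small $s$ the last term is absorbed by the usual covering argument, which bounds $[D^2u]_{\alpha_0}$. Now repeat this with the linear Schauder estimate \cite[Section 6.7]{GT} for the operator linearized at $D^2u(y)$. The new error has $C^\alpha$ seminorm at most $C_Ms^{\alpha_0}[D^2u]_\alpha$ and is absorbed in the same way.
\end{proof}

\section{A Weighted Estimate in the Normal Direction}\label{S3}

In Sections \ref{S3}--\ref{S5}, $u\in C^2(\bom)$ solves the equation in $\Om$ and the boundary condition near $0\in\pom$. By the proof of Lemma \ref{grad}, $|Du|\le C$ near $0$. There $\Om=\{x_n>g(x')\}$, where $g$ is convex, $g(0)=0$ and $Dg(0)=0$. Put
\[d=x_n-g(x'),\qquad v(x',d)=u(x),\qquad Y=D^2v-v_dD^2g,\]
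where $D^2g$ is regarded as an $n\times n$ matrix with zero last row and column. Then $Y[\xi]=D^2u[\xi+(Dg\cdot\xi')e_n]$, so that $Y>0$, $\det Y=f$ and $Y_{nn}=u_{nn}$. Let $Y'$ be the upper left $(n-1)\times(n-1)$ block of $Y$.

By \eqref{G}, on $\{d=0\}$ the inequality $G\ge0$ can be solved for the derivative in $d$. Thus the boundary condition becomes
\begin{equation}\label{H}
v_d=H(x',v,D'v)\quad\text{on }\{d=0\},
\end{equation}
where $H(x',z,p')$ is convex in $p'$ and has universal $C^2$ bounds on bounded sets. In particular,
\begin{equation}\label{mixed}
|D'v_d|\lesssim1+\|Y'\|\quad\text{on }\{d=0\}.
\end{equation}
The following a priori estimate is the core of the paper.

\begin{Theorem}\label{pog}
There are universal constants $b\ge8$, $N$ and $\rho_0$ with the following property. Let $\rho\le\rho_0$. Suppose that $|u|\le1$ in $\bar B_{16\rho}$, that
\begin{equation}\label{hyp}
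G(x,u,0)\ge0\ \text{ on }\pom\cap B_{16\rho},\qquad |D^2u|\le M_0\ \text{ in }\{u\le0\}\cap(\bar B_{16\rho}\setminus B_\rho),
\end{equation}
and put $\N=\max\{\|Y'\|,\,Nd\,u_{nn}\}$. Then $(-u)_+^b\,\N\le C_{\rho,M_0}$ in $\bar B_{16\rho}$.
\end{Theorem}

The proof occupies this section and the next. The constants are chosen in the order $b,N,K_1,K_2,\rho_0$, where $K_1$ and $K_2$ appear in Section \ref{S4}. Once $b$ is fixed, $c$, $C$ and $\lesssim$ may depend on it, but not on $N,K_1,K_2$ or $\rho$. Constants $C_*$ may also depend on $N,K_1,K_2$.

Let $\M$ be the maximum of $(-u)_+^b\N$ in $\bar B_{16\rho}$, attained at $x_*$, and put
\[\tau=-u(x_*)\le1,\qquad M=\N(x_*)=\M\tau^{-b}.\]
We assume that $\M$ is as large as we wish in terms of all the other constants, including $\rho$ and $M_0$, and seek a contradiction. Then $x_*\in B_\rho$ and $M\tau^8\ge\M$.

\begin{Lemma}\label{normal}
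If $b$ is large and $N\rho$ is small, then $Nd\,u_{nn}<M$ at $x_*$. Hence $\|Y'(x_*)\|=M$.
\end{Lemma}

\begin{proof}
Suppose that equality holds at $z=x_*$. Then $z\in\Om$. Put $\hat u=u-\ell_z$. For a small universal $c_1\le1/16$, let $h$ be the largest number in $(0,c_1\tau]$ such that
\[S=S_h(z)\subset\Om\cap B_{4\rho}\qquad\text{and}\qquad|\ell_z+\tau|\le\tau/8\ \text{ in }S.\]
Since $u$ is Lipschitz, $B_{ch}(z)\subset S$. Hence $h\lesssim d(z)$ and, by \eqref{sec}, $u_{nn}(z)\lesssim1/h$. There are four cases.

{\bf Case 1}: $h=c_1\tau$. Then $M\lesssim N/\tau$, which is false for large $\M$.

{\bf Case 2}: $\sup_S|\ell_z+\tau|=\tau/8$. By \eqref{sec} there is $x\in z+\frac12(\bar S-z)$ with $\ell_z(x)\le-(1+c_2)\tau$, where $c_2$ is universal. We take $c_1\le c_2/2$, so that $-u(x)\ge(1+c_1)\tau$. The concavity of $d$ gives $d(x)\ge d(z)/2$, and $u_{nn}(x)\gtrsim u_{nn}(z)$ by \eqref{sec}. Thus $(-u)^b\N\ge c(1+c_1)^b\M$ at $x$, with $c$ independent of $b$. We fix $b\ge8$ so large that this is impossible.

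{\bf Case 3}: $\bar S$ contains a point of $\partial B_{4\rho}$. The midpoint of this point and $z$ lies in $\{u<0\}\setminus B_\rho$. By \eqref{sec} and \eqref{hyp}, $u_{nn}(z)\lesssim M_0$, which is false for large $\M$.

{\bf Case 4}: $\bar S$ contains a point $y\in\pom$. We first show that, with $s_0=C_1h/d(z)$ and $C_1$ universal, there is a point
\begin{equation}\label{y1}
y_1\in\pom\cap\big(z+2(S-z)\big)\quad\text{with}\quad\hat u(y_1)\le2h,\quad \hat u_n(y_1)\ge-s_0.
\end{equation}
Let $l(x)=x_n-g(y')-Dg(y')\cdot(x'-y')$. Then $l\ge0$ in $\bom$, $l(y)=0$ and $l(z)\ge d(z)$. Take any $s\in[0,s_0]$ and any $p$ with $p_n\ge0$ and $|p\cdot(x-z)|\le h/4$ in $S$. We minimize
\[\hat u(x)-p\cdot(x-z)+s\,l(x)\]
over $\bom$. The value at $y$ is at most $5h/4$. If $x\in z+t(\partial S-z)$ with $t\ge1$, then $\hat u(x)\ge th$ by convexity, and the value at $x$ is at least $3th/4$. So every minimizer lies in $z+2(S-z)$ and satisfies $\hat u\le2h$. A minimizer on $\pom$ also satisfies $\hat u_n\ge p_n-s$, and gives \eqref{y1}.

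If all the minimizers were interior, all the vectors $p-sDl$ would lie in the gradient image of $\Om\cap(z+2(S-z))$. Normalize so that $h=1$ and $B_c\subset S-z\subset B_C$. The admissible $p$ then fill a half ball of radius $c$, and the vector $s_0Dl$ has length $\gtrsim s_0l(z)\ge C_1$. So the gradient image has measure at least $cC_1$. It also has measure at most $C$, by the equation. This proves \eqref{y1} for large $C_1$.

We have $|y_1-z|\le10\rho$ and $-u(y_1)\ge5\tau/8$. For $0<t\le t_0:=c\tau$ let $x_t=y_1+t(z-y_1)$, and let $y_t^*\in\pom$ be the point vertically below $x_t$. The boundary arc from $y_1$ to $y_t^*$ has length $\lesssim t\rho$. It lies in $B_{16\rho}\cap\{-u\ge\tau/2\}$, where $\|Y'\|\le2^bM$. By \eqref{mixed} and convexity,
\[\hat u_n\ge-s_0-Ct\rho M\quad\text{on the segment }[y_t^*,x_t].\]
This segment has length $d(x_t)\ge t\,d(z)$, and $\hat u(x_t)\le2h$. Hence
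\[\hat u(x_t-\sigma e_n)\lesssim h\qquad\text{for }\sigma=\min\Big\{t\,d(z),\ \frac{h}{s_0+t\rho M}\Big\}.\]
Both $x_t$ and $x_t-\sigma e_n$ therefore lie in $z+C(S-z)$, so $\sigma\|e_n\|_S\lesssim1$. By \eqref{sec},
\[u_{nn}(z)\lesssim\frac h{\sigma^2}\lesssim\frac{h}{t^2d(z)^2}+\frac{t^2\rho^2M^2}{h}.\]
Choose $t^2=\min\{t_0^2,\ h/(\rho Md(z))\}$ and use $h\lesssim d(z)$. We obtain
\[M=Nd\,u_{nn}(z)\le CN(\rho M+\tau^{-2}).\]
This is false if $CN\rho\le1/2$ and $\M$ is large.
\end{proof}

\section{A Contact Transformation and the Tangential Estimate}\label{S4}

We keep the notation of Section \ref{S3}. Our goal is to show that $\|Y'(x_*)\|<M$.

\subsection{The transformation}
Let $N\ge4^{b+2}$ and $N\rho\le1$, and put
\[A=4^{b+2}M/N\le M,\qquad \U=\{u<-\tau/4\}\cap B_{16\rho}.\]
The number $A\tau$ is large, and in $\U$ we have $\|Y'\|\lesssim M$ and $d\,u_{nn}\le A/16$. Define
\[\delta=d\Big(1+\frac{u_n}A\Big),\qquad q=A\log\Big(1+\frac{u_n}A\Big),\qquad P=(x',\delta),\qquad U(P)=u-d\,u_n+\delta q .\]
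Since $\partial\delta/\partial d>0$, the map $x\mapsto P$ is a $C^1$ diffeomorphism. It takes $\pom$ into $\{\delta=0\}$ and moves points by less than $\rho/10$. We identify $x$ with $P$. Differentiation gives
\[D'U=D'v,\qquad U_\delta=q.\]
Hence $U$ is $C^2$ up to $\{\delta=0\}$, $|DU|\le C$ and $|U-u|\le C/A$. Put
\[E(q)=A(e^{q/A}-1)=u_n,\qquad m=e^{-q/A}\in[\tfrac12,2],\qquad X=D^2U-E(q)D^2g,\qquad\theta=\frac{\delta X_{nn}}A.\]

\begin{Lemma}\label{contact}
The matrix $X$ is positive definite, $\theta<1$, and
\begin{equation}\label{eqU}
F(X):=\log\det X-\log\Big(1-\frac{\delta X_{nn}}A\Big)=\log f-\frac{2q}A .
\end{equation}
If $\xi_n=0$, then $X[\xi]\le Y[\xi]$. In $\U$ we also have $\theta\le1/8$, $Y[\xi]\le3X[\xi]$ and $|\partial_\xi d|\lesssim|\xi|$, where $d$ is regarded as a function of $P$.
\end{Lemma}

\begin{proof}
Let a dot denote the derivative along a vector $\zeta$ in the variables $P$, and let $J$ be the differential of $P\mapsto(x',d)$. From $d=m\delta$ and $v_d=E(q)$ we get
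\[\dot q=X[\zeta,e_n],\qquad\dot d=m\Big(\zeta_n-\frac\delta A\dot q\Big),\qquad\dot v_d=\frac{\dot q}m .\]
Therefore $D^2v[J\zeta]=\sum_{i<n}\dot U_i\zeta_i+\dot v_d\dot d=D^2U[\zeta]-\frac\delta A\dot q^2$, that is,
\begin{equation}\label{XY}
X[\zeta]=Y[J\zeta]+\frac\delta AX[\zeta,e_n]^2 .
\end{equation}
Thus $X>0$. Next, $\det J=m(1-\theta)$ is the reciprocal of $\partial\delta/\partial d=m^{-1}+d\,u_{nn}/A$. So $(1-\theta)^{-1}=1+m\,d\,u_{nn}/A$, which gives the bounds for $\theta$. Taking determinants in \eqref{XY} gives $(1-\theta)\det X=fm^2(1-\theta)^2$, which is \eqref{eqU}.

If $\zeta=\xi$ and $\xi_n=0$, then $\xi=J\xi-\dot d\,e_n$ and $Y[J\xi,e_n]=\dot v_d$. Hence
\[Y[\xi]=Y[J\xi]+\frac\delta A\dot q^2\Big(2+\frac{m\,d\,u_{nn}}A\Big).\]
Comparing this with \eqref{XY} gives both inequalities between $X[\xi]$ and $Y[\xi]$. Finally, in $\U$ we have $\dot d^{\,2}\le4(\delta/A)X[\xi]\lesssim N\rho|\xi|^2$.
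\end{proof}

In particular $|D'^2U|\le\N+C$. The operator $F$ is strictly concave in the range that we need.

\begin{Lemma}\label{concave}
Fix $\delta\ge0$. Let $X,\tilde X>0$ satisfy $\delta X_{nn},\,\delta\tilde X_{nn}\le A/4$. Then $X^{-1}\le DF(X)\le2X^{-1}$, and for every $e\ne0$,
\[F(\tilde X)\le F(X)+DF(X)\cdot(\tilde X-X)-\frac18\min\Big\{1,\Big|\frac{\tilde X[e]}{X[e]}-1\Big|^2\Big\}.\]
\end{Lemma}

\begin{proof}
We have $DF=X^{-1}+\frac\theta{1-\theta}X_{nn}^{-1}e_n\otimes e_n$ and $X_{nn}^{-1}e_n\otimes e_n\le X^{-1}$. This gives the first statement. The function $F-\frac12\log\det$ is concave for $\theta\le1/4$, because its second derivative in a direction $Z$ is
\[-\frac12|X^{-1/2}ZX^{-1/2}|^2+\frac{\theta^2}{(1-\theta)^2}\frac{Z_{nn}^2}{X_{nn}^2}\le0 .\]
The function $\frac12\log\det$ lies below its tangent plane at $X$ by $\frac12\sum_j(\lambda_j-1-\log\lambda_j)$, where the $\lambda_j$ are the eigenvalues of $X^{-1}\tilde X$. Now use $\max_j|\lambda_j-1|\ge|\tilde X[e]/X[e]-1|$ and $\lambda-1-\log\lambda\ge\frac14\min\{1,(\lambda-1)^2\}$.
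\end{proof}

On $\{\delta=0\}$ we have $U=v$, and \eqref{H} becomes
\begin{equation}\label{Hhat}
q=\hat H(x',U,D'U),\qquad\hat H=A\log(1+H/A).
\end{equation}
On the bounded range of its arguments, $\hat H$ has universal $C^2$ bounds and $\hat H_{p'p'}\ge-(C/A)I$. Put $\B\varphi=\varphi_\delta-\hat H_{p'}\cdot D'\varphi$. By \eqref{hyp}, $H(x',v,0)\le0$. The convexity of $H$ then gives $H_{p'}\cdot D'U\ge H=u_n$, and so
\begin{equation}\label{BU}
\B(-U)\ge-q+\frac{u_n}{1+u_n/A}\ge-\frac CA .
\end{equation}

\subsection{The three-point function}
Let $\alpha_1=\min\{\alpha,1/2\}$, $\gamma=\alpha_1/5$ and $\Phi(r)=r^2-r^{2+\gamma}$. For $r\le16\rho$ and small $\rho$,
\begin{equation}\label{Phi}
\Phi\ge\tfrac12r^2,\qquad r\Phi'\ge\tfrac74\Phi,\qquad r^2\Phi''\le2\Phi,\qquad r\Phi''\le(1-\gamma r^\gamma)\Phi' .
\end{equation}
Define
\[\omega=-\frac U\tau-\frac12+K_1\delta+K_2|x'|^2,\qquad\mu=2^{-14}M\omega^{-4}\quad\text{where }\omega>0 .\]
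We take $\rho$ so small that $K_2\rho\le1$ and that $K_1\delta+K_2|x'|^2\le1/8$ for $|P|\le8\rho$.

Consider points $P_0,P_1$ with the same last coordinate $\delta\ge0$ and with $|P_i|\le8\rho$. Write $P_1-P_0=re$ with $|e|=1$. Let $P=t_0P_0+t_1P_1$, where $t_i\ge0$ and $t_0+t_1=1$, and suppose that $|P|\le4\rho$ and $\omega(P)>0$. Put
\[W=t_0U(P_0)+t_1U(P_1)-U(P)-\mu(P)\Phi(r).\]

\begin{Lemma}\label{three}
For suitable $N,K_1,K_2,\rho_0$, and large $\M$, we have $W\le0$.
\end{Lemma}

\begin{proof}
Suppose not. Since $U\in C^2$, the function $\mu(P)$ is bounded on $\{W>0\}$. So $W$ attains a positive maximum, and there $r>0$ and $t_0,t_1>0$. A subscript $i=0,1$ denotes evaluation at $P_i$, and quantities without a subscript are evaluated at $P$. We write $\bar q=t_0q_0+t_1q_1$, and similarly for other quantities.

{\bf Step 1}. {\sl The position of the maximum.} Since $\omega\le2/\tau$, we have $\mu\gtrsim M\tau^4$. As $U$ is Lipschitz, $W>0$ gives $r\lesssim1/(M\tau^4)\le\tau^4/\M$. Put $\hat\tau=-U(P)$. Then $\hat\tau>3\tau/8$ because $\omega>0$, and $-u\ge\frac34\hat\tau$ on the segment $[P_0,P_1]$. So the segment lies in $\U$, and $|D'^2U|\lesssim M(\tau/\hat\tau)^b$ on it. Using $W>0$ again,
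\[\omega^{-4}\lesssim(\tau/\hat\tau)^b .\]
Since $\omega\le\hat\tau/\tau$ and $b\ge8$, it follows that $\hat\tau\approx\tau$. Therefore
\begin{equation}\label{sizes}
\omega\approx1,\qquad\mu\approx M,\qquad r\lesssim\frac1M,\qquad\frac r\tau+\frac{Mr^2}\tau\lesssim r^{1/2},\qquad|D\omega|\le\frac{C_*}\tau ,
\end{equation}
where we used $\tau^{-1}\le M^{1/8}$. If $|P|\ge2\rho$, then \eqref{hyp} would give $\mu\lesssim1+M_0$, which is false. So $\delta\ge0$ is the only constraint that can be active.

Varying $r$, with $P$, $e$ and $t_i$ fixed, we obtain
\begin{equation}\label{long}
M':=\frac{U_e(P_1)-U_e(P_0)}r=\frac{\mu\Phi'}{t_0t_1r},\qquad t_1U_{ee}(P_0)+t_0U_{ee}(P_1)\le\frac{\mu\Phi''}{t_0t_1}\le(1-\gamma r^\gamma)M'.
\end{equation}
Since $M'\lesssim M$, this shows that $t_0t_1\approx1$ and $M'\approx M$. Translating the three points together, we obtain
\begin{equation}\label{first}
\overline{D'U}-D'U=\Phi D'\mu,\qquad\bar q-q\le\Phi\mu_\delta,\quad\text{with equality if }\delta>0 .
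\end{equation}

{\bf Step 2}. {\sl We have $\delta>0$.} Suppose that $\delta=0$, and expand \eqref{Hhat} to second order about the values at $P$. The increments of $x'$ and $U$ are $O(r)$, and those of $D'U$ are $O(Mr)$. Also $|\bar U-U|\lesssim Mr^2$. Hence
\[\bar q-q\ge\Phi\,\hat H_{p'}\cdot D'\mu-Cr^2\Big(M+\frac{M^2}A\Big).\]
With \eqref{first} this gives $\B\mu\ge-CNM$, and so $\B\omega\le CN$ by \eqref{sizes}. On the other hand, \eqref{BU} gives $\B\omega\ge K_1-C$. We take $K_1$ to be a large multiple of $N$ and obtain a contradiction.

{\bf Step 3}. {\sl A matrix inequality.} Put $w=-\log\mu$. For $\zeta\in\R^n$ let
\[T_i\zeta=\zeta+w_\zeta(P)\,(P_i-P).\]
Move $P_i$ to $P_i+sT_i\zeta$, keeping $t_i$ fixed. Then $P$ moves to $P+s\zeta$ and $r$ becomes $r(1+sw_\zeta)$. The second variation and \eqref{Phi} give
\begin{equation}\label{second}
\begin{split}
\sum_it_iD^2U(P_i)[T_i\zeta]-D^2U[\zeta]&\le r^2\Phi''\mu w_\zeta^2+2r\Phi'\mu_\zeta w_\zeta+\Phi\mu_{\zeta\zeta}\\
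&\le-\Phi\mu\Big(w_{\zeta\zeta}+\frac12w_\zeta^2\Big)=-\Phi\mu\Big(\frac{4\omega_{\zeta\zeta}}\omega+\frac14w_\zeta^2\Big).
\end{split}
\end{equation}
Write $Q=D^2g\ge0$, $\kappa=|q_1-q_0|\lesssim1$ and $\tilde X_i=T_i^TX_iT_i$. The left side of \eqref{second} equals $\sum_it_i\tilde X_i[\zeta]-X[\zeta]+\mathcal I$, where
\[\begin{split}
\mathcal I={}&\sum_it_iE_iQ_i[T_i\zeta]-EQ[\zeta]\\
={}&(\bar E-E)Q[\zeta]+\bar E(\bar Q-Q)[\zeta]+t_0t_1(E_1-E_0)(Q_1-Q_0)[\zeta]\\
&+2t_0t_1r\,w_\zeta\,(E_1Q_1-E_0Q_0)[\zeta,e]+O(r^2w_\zeta^2).
\end{split}\]
The function $x'\mapsto D^2g(x')[\zeta]$ is nonnegative and has $C^2$ norm $\lesssim|\zeta'|^2$. So its gradient is $\lesssim|\zeta'|\,Q[\zeta]^{1/2}$. Consequently
\[|(\bar Q-Q)[\zeta]|\lesssim r^2|\zeta'|^2,\qquad|(Q_1-Q_0)[\zeta]|\lesssim r|\zeta'|\,Q[\zeta]^{1/2}+r^2|\zeta'|^2 .\]
The Cauchy-Schwarz inequality for $Q$ gives
\[|(E_1Q_1-E_0Q_0)[\zeta,e]|\lesssim\kappa\,Q[\zeta]^{1/2}+r|\zeta'| .\]
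The gain from the transformation is the inequality $E''\ge1/(2A)$. Together with \eqref{first} it gives
\[\bar E-E\ge E'(q)\,\Phi\mu_\delta+\frac{t_0t_1\kappa^2}{4A}.\]
By Young's inequality we conclude that
\[\mathcal I\ge-\frac{4\Phi\mu}\omega E'\omega_\delta\,Q[\zeta]+\frac{t_0t_1\kappa^2}{8A}Q[\zeta]-CAr^2\big(|\zeta'|^2+w_\zeta^2\big).\]
Since $A\lesssim M/N$ and $\Phi\mu\approx Mr^2$, we can fix $N$ so that $CAr^2\le\frac14\Phi\mu$. The terms with $w_\zeta^2$ are then absorbed in \eqref{second}. Moreover, $E(q)\le qE'(q)$, and so
\[\begin{split}
\omega_{\zeta\zeta}-E'\omega_\delta\,Q[\zeta]&=-\frac1\tau\big(X[\zeta]+(E-qE')Q[\zeta]\big)+2K_2|\zeta'|^2-K_1E'Q[\zeta]\\
&\ge-\frac1\tau X[\zeta]+(2K_2-CK_1)|\zeta'|^2 .
\end{split}\]
We take $K_2$ to be a large multiple of $K_1$, so that the terms with $|\zeta'|^2$ are absorbed as well. By \eqref{sizes}, what remains is
\begin{equation}\label{matrix}
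t_0\tilde X_0+t_1\tilde X_1+\frac{c\kappa^2}AQ\le(1+Cr^{1/2})X .
\end{equation}

{\bf Step 4}. {\sl The three values of $U_{ee}$ are close.} By \eqref{sizes}, $|\det T_i-1|\le C_*r^{1/2}$. By the triangle inequality for the form $X_i$,
\[\Big|\big(\delta(\tilde X_i)_{nn}/A\big)^{1/2}-\theta_i^{1/2}\Big|\le|w_\delta|\big(\delta X_i[P_i-P]/A\big)^{1/2}\le C_*r^{1/2}.\]
Hence Lemma \ref{concave} applies to $X$ and $\tilde X_i$, and $|F(\tilde X_i)-F(X_i)|\le C_*r^{1/2}$. By Lemma \ref{contact}, the points $x$ corresponding to $P_0,P_1,P$ are within distance $Cr$ of each other. By \eqref{first} and \eqref{sizes}, $|\bar q-q|\le C_*r^{1/2}$. Thus \eqref{eqU} gives
\[t_0F(\tilde X_0)+t_1F(\tilde X_1)-F(X)\ge-C_*r^{\alpha_1}.\]
We bound the left side from above by Lemma \ref{concave} and \eqref{matrix}. Since $\operatorname{tr}(X^{-1}Q)\ge Q[e]/X[e]\gtrsim Q[e]/M$, we obtain
\[\sum_i\min\Big\{1,\Big|\frac{\tilde X_i[e]}{X[e]}-1\Big|^2\Big\}+\frac{\kappa^2Q[e]}{M^2}\le C_*r^{\alpha_1}.\]
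Now $T_ie=(\det T_i)e$, $Q[e]\lesssim1$ and $|q_i-q|\le\kappa+C_*r^{1/2}$. Since $U_{ee}=X[e]+E\,Q[e]$, it follows that
\begin{equation}\label{close}
|U_{ee}(P_i)-U_{ee}(P)|\le C_*Mr^{\alpha_1/2},\qquad i=0,1 .
\end{equation}

{\bf Step 5}. {\sl The contradiction.} Let $\sigma=r^{\alpha_1/4}$. Move $P_0$ and $P_1$ with velocity $e$, and move $P$ with velocity $(1+\sigma)e$. Then $r$ is constant and $t_1$ changes at the rate $\sigma/r$. The second variation gives
\[t_0U_{ee}(P_0)+t_1U_{ee}(P_1)+2\sigma M'\le(1+\sigma)^2\big(U_{ee}(P)+\Phi\mu_{ee}\big).\]
By \eqref{sizes}, $\Phi|\mu_{ee}|\le C_*Mr^2(M\tau^{-1}+\tau^{-2})\le C_*Mr^{1/2}$. Using \eqref{close} and dividing by $2\sigma$, we get
\[M'\le U_{ee}(P)+C_*Mr^{\alpha_1/4}.\]
But \eqref{long} and \eqref{close} give $U_{ee}(P)\le M'-cMr^\gamma+C_*Mr^{\alpha_1/2}$. Hence $r^{\gamma}\le C_*r^{\alpha_1/4}$. This is false for large $\M$, because $\gamma<\alpha_1/4$ and $r\lesssim1/\M$.
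\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{pog}]
At the point corresponding to $x_*$ we have $\omega\ge1/4$, and so $\mu\le2^{-6}M$. Apply Lemma \ref{three} there with $t_0=t_1=1/2$ and let $r\to0$. This gives $U_{ee}\le8\mu\le M/8$ for every unit vector $e\perp e_n$. By Lemma \ref{contact}, $\|Y'(x_*)\|\le\frac38M+C<M$. This contradicts Lemma \ref{normal}.
\end{proof}

\section{The Double Normal Estimate}\label{S5}

\begin{Theorem}\label{full}
If $\|Y'\|\le M_1$ in $B_{\rho_1}$, then $|D^2u|\le C$ in $B_c$. Here, and in the proof, the constants may also depend on $M_1$ and $\rho_1$.
\end{Theorem}

\begin{proof}
{\bf Step 1}. {\sl Normalization.} Fix $y\in\pom$ near $0$ and subtract $\ell_y$ from $u$. By an affine change of variables with bounded distortion, we may assume that $y=0$, that the tangent plane of $\pom$ is $\{x_n=0\}$, and that $G_p$ is a positive multiple of $e_n$ at $0$. By \eqref{mixed}, $|Du|\lesssim|x|$ and $u\lesssim|x|^2$ on $\pom$ near $0$. Expanding the boundary condition, we find $a\in\R^{n-1}$ with $|a|\lesssim1$ and
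\begin{equation}\label{un}
u_n\le a\cdot x'+C_0|x'|^2\quad\text{on }\pom\text{ near }0 .
\end{equation}
At each point near $0$, the form $D^2u$ is bounded on a hyperplane that is uniformly transversal to $e_n$. By Hadamard's inequality its cofactors are $\lesssim1+u_{nn}$. Hence
\begin{equation}\label{low}
D^2u\ge c\,(1+u_{nn})^{-1}I .
\end{equation}

{\bf Step 2}. {\sl Quadratic growth along $e_n$.} Let $\gamma=\alpha/2$ and
\[\chi(\sigma)=2\sigma-\sigma^{1+\gamma},\qquad\varphi(t)=t-t^{1+\gamma/2},\qquad k(t)=\eps\log(1+L\varphi(t)).\]
We choose $\eps$ small, then $r_1\le\eps/4$ small, and then $L\ge4/\eps$ large. On $(0,r_1]$ we have $\varphi'\ge1/2$, the function $k$ is concave, and
\begin{equation}\label{k}
k'\ge1,\qquad tk'\le\min\{\eps,k\},\qquad\frac{|k''|}{k'}\ge\frac{k'}\eps+\frac\gamma2t^{\gamma/2-1}.
\end{equation}
Fix a small $r_0$. For $x\in\bom$ and $\sigma\ge0$, with $|x'|\le r_0$ and $t:=x_n+\sigma\le r_1$, put
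\[Z=u(x+\sigma e_n)-u(x)-\sigma\big(a\cdot x'+C_1|x'|^2\big)-\chi(\sigma)k(t).\]
We fix $C_1\ge C_0$, independent of $\eps,r_1,L$, so that $Z\le0$ when $|x'|=r_0$. For large $L$ we also have $Z\le0$ when $t=r_1$. We claim that $Z\le0$ everywhere.

Otherwise $Z$ has a positive maximum, at which $\sigma>0$. If $x\in\pom$, we raise $x$ and keep $x^+=x+\sigma e_n$ fixed. By \eqref{un}, the derivative of $Z$ is then at least $\chi'k>0$. So $x\in\Om$. Varying $\sigma$ alone gives
\[0\le u_{nn}(x^+)\le4k'-\gamma\sigma^{\gamma-1}k .\]
By \eqref{k}, this implies $\sigma^{\gamma-1}\lesssim1/t$, and therefore $\sigma^{\alpha-1}\lesssim t^{\gamma-1}$. By \eqref{low}, it also implies $D^2u(x^+)\ge(c/k')I$. Varying $x$ alone gives
\[\begin{split}
D^2u(x)&\ge D^2u(x^+)-2C_1\sigma I+\sigma|k''|\,e_n\otimes e_n\\
&\ge(1-C\sigma k')\big(D^2u(x^+)+\sigma|k''|\,e_n\otimes e_n\big),
\end{split}\]
where $C\sigma k'\le C\eps\le1/2$. We take determinants and use $u^{nn}(x^+)\ge1/u_{nn}(x^+)\ge1/(4k')$. This gives
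\[1+\frac{\sigma|k''|}{4k'}\le1+C\sigma k'+C\sigma^\alpha,\qquad\text{and so}\qquad\frac{|k''|}{k'}\le C\big(k'+t^{\gamma-1}\big).\]
The constant is independent of $\eps,r_1,L$, so this contradicts \eqref{k} for small $\eps$ and $r_1$. The claim follows. Taking $x=0$ gives $u(\sigma e_n)\le2\eps L\sigma^2$ for $\sigma\le r_1$.

{\bf Step 3}. {\sl Conclusion.} We now have $u\lesssim|x|^2$ both on $\pom$ and on the $x_n$-axis. Near $0$, a point $x$ with $x_n\ge C|x'|^2$ is the midpoint of a point of $\pom$ and a point of the axis, so $u(x)\lesssim|x|^2$ by convexity. At the other points the same bound follows from the Lipschitz estimate. Thus $S_h(0)$ contains a ball of radius $c\sqrt h$, and by (b) its diameter is $\lesssim\sqrt h$. In the original variables, we have proved that
\[c|x-y|^2\le u-\ell_y\le C_2|x-y|^2\quad\text{in }B_c(y),\qquad\text{for all }y\in\pom\cap B_c .\]
Let $z=y+s\nu(y)$ with $s$ small. Put $l=\ell_y+2C_2s\,\nu(y)\cdot(x-y)$ and $S=\{u<l\}$. Then $B_s(z)\subset S\subset B_{Cs}(z)$ and $(l-u)(z)\ge C_2s^2$. The set $S$ does not meet $\pom$, because $\nu(y)\cdot(x-y)\lesssim|x-y|^2$ there. After rescaling, (d) gives $|D^2u(z)|\le C$.
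\end{proof}

\section{The Blow-up Set and Global Solvability}\label{S6}

Let $V\subset\R^n$ be open and let $\Gamma=V\cap\pom$. Suppose that $u_k\in C^{2,\alpha}(\bom)$ converge uniformly to $u$ and satisfy
\[\det D^2u_k=f_k\ \text{ in }\Om,\qquad G_k(x,u_k,Du_k)=0\ \text{ on }\Gamma .\]
We assume that $\lambda\le f_k\le\Lambda$ and that the $f_k$ are bounded in $C^\alpha$. We also assume that the $G_k$ satisfy \eqref{G} on $\Gamma$ with a common $\eta$, and that $G_k\to G$ in $C^2_{loc}$ for $x\in V\cap\bom$.

The {\sl blow-up set} $\Sigma$ consists of the points of $\Om\cup\Gamma$ that have no neighborhood in which $D^2u_k$ is bounded uniformly in $k$. It is relatively closed. Outside $\Sigma$, the $u_k$ are locally bounded in $C^{2,\alpha}$ by Lemma \ref{schauder} and its interior version, and $u$ is locally uniformly convex and $C^{2,\alpha}$.

\begin{Theorem}\label{mp}
Let $w\in C^1(\bom)$ be strictly convex. If the restriction of $w-u$ to $\Sigma$ has a local maximum at $x_0\in\Sigma$, then $x_0\in\Gamma$ and $G(x_0,u(x_0),Dw(x_0))\le0$.
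\end{Theorem}

\begin{proof}
Suppose that $x_0\in\Om$, and let $\ell$ support $u$ at $x_0$. If $\{u=\ell\}=\{x_0\}$, then (d) applies uniformly to the sets $\{u_k<\ell+h\}$, for a fixed small $h$ and large $k$. This would give $x_0\notin\Sigma$. So by (c), $x_0$ lies inside a segment on which $u$ is affine. The points of this segment in $\Om$ belong to $\Sigma$, and $w-u$ is strictly convex along it. Hence $x_0$ cannot be a local maximum.

Now let $x_0=0\in\Gamma$, and suppose that $G(0,u(0),Dw(0))>0$. Put $\ell=u(0)+Dw(0)\cdot x$. For small $\rho$ and large $k$ we have $G_k(x,u_k,D\ell)>0$ on $\pom\cap B_{16\rho}$. Since $w$ is strictly convex, we also have $u>\ell$ on $\Sigma\cap\bar B_{16\rho}\setminus\{0\}$. Hence there is a small $\tau_0>0$ such that the compact set
\[\{u\le\ell+2\tau_0\}\cap(\bar B_{16\rho}\setminus B_\rho)\]
does not meet $\Sigma$. On this set $|D^2u_k|\le M_0$ for some $M_0$.

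For large $k$, Theorem \ref{pog} therefore applies to $u_k-\ell-\tau_0$, with the boundary operator shifted accordingly. The universal constants are independent of $k$, by Lemma \ref{grad}. We obtain a uniform bound for $\|Y'\|$ in a fixed neighborhood of $0$. By Theorem \ref{full}, $0\notin\Sigma$, which is a contradiction.
\end{proof}

The next lemma gives both Theorem \ref{T3} and the approximation of weak solutions. We denote by $\partial\bar u(x)$ the set of slopes of the affine functions that support $\bar u$ on $\bom$ at $x$.

\begin{Lemma}\label{exist}
Let $G$ be as in Theorem \ref{T3}. Suppose that $\bar u\in C(\bom)$ and $w\in C^\infty(\bom)$ are convex and that $\det D^2\bar u\le f$. Suppose also that there are $x_c\in\Om$ and $c_0>0$ such that, for all $x\in\pom$ and $p\in\partial\bar u(x)$,
\begin{equation}\label{super}
G(x,\bar u,p)\le0<G(x,\bar u,Dw),\qquad(p-Dw)\cdot(x_c-x)\le-c_0 .
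\end{equation}
Then \eqref{main} has a solution $u\in C^{2,\alpha}(\bom)$ with $u\le\bar u$.
\end{Lemma}

\begin{proof}
Put $u^0=w+L|x-x_c|^2-L'$, $f^0=\det D^2u^0$ and
\[G^0(x,z,p)=(p-Dw)\cdot(x_c-x)+2L|x-x_c|^2e^{u^0(x)-z}.\]
Choose $L$ so that $f^0\ge f$, and then $L'$ so that $2L|x-x_c|^2e^{u^0-\bar u}<c_0$. We apply the method of continuity to
\[f^t=tf+(1-t)f^0,\qquad G^t=tG+(1-t)G^0,\qquad0\le t\le1 .\]
The $G^t$ satisfy \eqref{G} uniformly, $G^t_z<0$, and $u^0$ is a solution for $t=0$. The set of $t$ for which there is a $C^{2,\alpha}(\bom)$ solution is open, by the implicit function theorem and \cite[Theorem 6.31]{GT}. It remains to bound these solutions in $C^{2,\alpha}$.

Let $u$ be a solution for some $t$. If $\max(u-\bar u)>0$, then by (a) the maximum is attained at some $x\in\pom$. There $Du(x)\in\partial\bar u(x)$, and so $0=G^t(x,u,Du)<G^t(x,\bar u,Du)\le0$. This contradiction shows that $u\le\bar u$.

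Next, choose $C$ so that $G^t(x,u^0-C,Du^0)>0$ for all $t$. If $\max(u^0-C-u)>0$, the maximum is attained at some $x\in\pom$, where $Du-Du^0$ is a nonnegative multiple of $\nu$. Then $G^t(x,u,Du)>0$, which is false. So $u\ge u^0-C$, and Lemma \ref{grad} bounds $Du$. Moreover, for some $c_1>0$ independent of $t$,
\begin{equation}\label{bar}
G^t(x,u,Dw)\ge G^t(x,\bar u,Dw)\ge c_1\quad\text{on }\pom .
\end{equation}

If the Hessians were not uniformly bounded, there would be solutions $u_k\to u$, with $t_k\to t$, whose blow-up set $\Sigma\subset\bom$ is compact and not empty. The function $w+\eps|x|^2-u$ attains its maximum on $\Sigma$. For small $\eps>0$, Theorem \ref{mp} contradicts \eqref{bar}. So the Hessians are bounded, and Lemma \ref{schauder} completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
Fix $x_c\in\Om$, and let $\psi$ be the fourth power of the Minkowski functional of $\Om$ centered at $x_c$. Then $\psi\in C^2(\bom)$ is convex. On $\pom$ we have $\psi=1$, $D\psi=-|D\psi|\nu$ and $D\psi\cdot(x_c-x)=-4$. Note that for convex $\bar u\in C^1(\bom)$ and $x\in\pom$, the set $\partial\bar u(x)$ consists of the vectors $D\bar u(x)-\sigma\nu$ with $\sigma\ge0$.

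Given $u_0$ as in (i), put $\bar u=u_0+s(\psi-1)-s'$. We choose $s>0$ so small that $\det D^2\bar u<f$. By obliqueness, we can then choose $s'>0$ so small that $G(x,\bar u,D\bar u)<0$ on $\pom$. Since $G_z<0$, we have $G(x,\bar u,Du_0)>0$ on $\pom$. So \eqref{super} holds if $w$ is a smooth convex function close to $u_0$ in $C^1$, and Lemma \ref{exist} gives a solution. Conversely, if there is a $C^{2,\alpha}$ solution, the implicit function theorem gives one with density $(1-\eps)f$, which serves as $u_0$.

Let $u$ be the classical solution and $v$ a weak solution. By (a), a positive maximum of $v-u$ would be attained on $\pom$, where $0\le G(x,v,Du)<G(x,u,Du)=0$. So $v\le u$, and in the same way $u\le v$.

For (ii), take $w=0$ and $\bar u=L(\psi-1)-L'$. Choose $L'$ so that $G(x,-L',0)>0$ on $\pom$, and then $L>0$ so that $G(x,-L',LD\psi)\le0$ on $\pom$. Lemma \ref{exist} applies when $f>\lambda_0:=\max\det D^2\bar u$. If $G(x,0,0)=0$, we use (i) with $u_0=0$.
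\end{proof}

\section{$C^{2,\alpha}$ Regularity of Weak Solutions}\label{S7}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Subtracting $\ell$, we may assume that $\ell=0$ and that $\{u<0\}$ is not empty. Let $\Gamma_0=\pom\cap\{u\le0\}$. Choose $\eps_0>0$ and a smooth function $0\le\chi\le1$, equal to $1$ in an open set $V\supset\Gamma_0$, such that
\[\pom\cap\operatorname{supp}\chi\subset\Gamma\qquad\text{and}\qquad G(x,u+\eps_0,0)>0\ \text{ on }\pom\cap\operatorname{supp}\chi .\]
The minimum of $u$ is not attained on $\pom$, since at such a point the definition of weak solution would give $G(x,u,0)\le0$. So there are $x_c\in\Om$ and $c_0>0$ with $u\ge u(x_c)+c_0$ on $\pom$. By convexity,
\[p\cdot(x_c-x)\le-c_0\qquad\text{for }x\in\pom,\ p\in\partial u(x).\]

For $\eps<\eps_0$, choose a smooth $\varphi$ with $|\varphi-u|\le\eps/2$, and put
\[R(x,z,p)=p\cdot(x_c-x)+e^{L(\varphi(x)-z)},\qquad G_\eps=(1-s)\chi G+\big(1-(1-s)\chi\big)R .\]
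We choose $L>0$ so large that $e^{-L\eps/2}<c_0$ and $e^{L\eps/2}>\operatorname{Lip}(u)\operatorname{diam}\Om$. We then choose $s>0$ so small that $G_\eps\to G$ in $C^2_{loc}$ for $x\in V$, as $\eps\to0$. The operator $G_\eps$ satisfies the hypotheses of Theorem \ref{T3}, and \eqref{super} holds for it with $\bar u=u+\eps$ and $w=0$. Lemma \ref{exist} gives $u_\eps\in C^{2,\alpha}(\bom)$ with
\[\det D^2u_\eps=f\ \text{ in }\Om,\qquad G_\eps(x,u_\eps,Du_\eps)=0\ \text{ on }\pom,\qquad u_\eps\le u+\eps .\]

We claim that $u_\eps\ge u-\eps$. Otherwise, by (a), $u-u_\eps$ attains a maximum greater than $\eps$ at some $x\in\pom$. There $Du_\eps\cdot(x_c-x)\ge-\operatorname{Lip}(u)\operatorname{diam}\Om$, and so $R(x,u_\eps,Du_\eps)>0$. If $\chi(x)>0$, we also have $G(x,u_\eps,Du_\eps)\ge G(x,u,Du_\eps)\ge0$. Hence $G_\eps>0$ at $x$, which is false.

Thus $u_\eps\to u$ uniformly. Let $\Sigma\subset\Om\cup(V\cap\pom)$ be the blow-up set along a sequence $\eps\to0$, and suppose that it meets $\{u<0\}$. For small $\sigma>0$, the maximum of $\sigma|x|^2-u$ over the compact set $\Sigma\cap\{u\le0\}$ is attained in $\{u<0\}$. It is therefore a local maximum on $\Sigma$. Since $G(x,u,2\sigma x)>0$ on $\Gamma_0$ for small $\sigma$, this contradicts Theorem \ref{mp}. Hence $u$ is locally $C^{2,\alpha}$ in $\{u<0\}$.
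\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
If $u$ is $C^2$ near $x_0$, it is uniformly convex there, and its tangent plane satisfies (i) and (ii).

Conversely, we may assume that $x_0=0$ and $\ell_0=0$, so that $G(0,0,0)=0$. By obliqueness, there is a unique vector of the form
\[\xi=G_x(0,0,0)+s\,\nu(0)\qquad\text{with}\qquad\xi\cdot G_p(0,0,0)=1 .\]
Since $|\nu(0)\cdot x|\lesssim|x|^2$ on $\pom$, Taylor's formula gives
\[G(x,z,\eps\xi)\ge\xi\cdot x+\eps-C_0\big(|x|^2+|z|+\eps^2\big)\qquad\text{for }x\in\pom,\ |z|\le1,\ 0<\eps\le1 .\]
Here $C_0$ depends only on $\Om$, $G$ and $\|\ell_0\|_{C^1}$. We take $K=C_0^2$.

By (i), the set $\pom\cap\{u\le\eps\,\xi\cdot x\}$ shrinks to $\{0\}$ as $\eps\to0$. For small $\eps$ it lies in $\Gamma$, and on it $K|x|^4\le u\le\eps\,\xi\cdot x$ by (ii). On this set we therefore have
\[G(x,u,\eps\xi)\ge\frac{K|x|^4}\eps+\frac{3\eps}4-C_0|x|^2\ge\frac\eps2 .\]
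By compactness, $\ell=\eps\,\xi\cdot x+\eps'$ satisfies the hypotheses of Theorem \ref{T2} for small $\eps'>0$. Since $u(0)<\ell(0)$, the solution is $C^{2,\alpha}$ near $0$.
\end{proof}

\section{Examples}\label{S8}

Both examples below are built from Pogorelov's singular solution \cite{P}. They show that neither condition in Theorem \ref{T1} can be omitted.

\begin{Example}\label{E1}
Let $n\ge4$. Write $x=(x_1,x'',x_n)$ and $s=2-\frac2{n-1}\in(1,2)$, and put
\[u(x)=(1+x_1^2)|x''|^s+\frac12x_n^2\qquad\text{in }\Om=B_\rho(\rho e_n).\]
For small $\rho$, the function $u$ is convex and $C^1$, and
\[\det D^2u=s^{n-2}(1+x_1^2)^{n-3}\big(2(s-1)(1+x_1^2)-4s\,x_1^2\big)\]
is smooth and positive. Let $\beta$ be a smooth oblique field equal to $e_n$ near $0$. Then $D_\beta u=x_n$ on $\pom$ near $0$. Since $x_n\ge|x|^2/(2\rho)$ in $\bom$, we have
\[u(x)\ge\frac{|x|^4}{8\rho^2}\quad\text{in }\bom .\]
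So $u$ is strictly convex at $0$ and separates quartically there, but it is not $C^{1,1}$ in any neighborhood of $0$. Hence the exponent $4$ in Theorem \ref{T1} cannot be increased, and $K$ cannot be replaced by an arbitrary positive constant.
\end{Example}

\begin{Example}[{\cite{W}, \cite[Section 9]{JT}}]\label{E2}
Let $n\ge3$ and $u=(1+x_n^2)|x'|^{2-2/n}$ in a small ball $B_\rho(0)$. Near $x_0=-\rho e_n$, the field
\[\beta=\Big(-x_nx',\ \big(1-\tfrac1n\big)(1+x_n^2)\Big)\]
is oblique and $D_\beta u=0$. Condition (ii) of Theorem \ref{T1} holds at $x_0$ with $\ell_0=0$. Condition (i) fails, and $u$ is singular at $x_0$.
\end{Example}

\end{document}
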